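\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Mb}{\overline M}
\newcommand{\Tb}{\overline\Theta}
\newcommand{\eps}{\varepsilon}
\newcommand{\an}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}

\title{On the degree of points on $X_1(p)$ over a $j$-invariant of given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every non-cuspidal closed point $x$ on the modular curve $X_1(p)$ has degree at least $c(\eps)\,p^{1-\eps}\,[\Q(j(x)):\Q]^{-1/3}$. Equivalently, if an elliptic curve $E$ over a number field of degree $d$ has a rational point of prime order $p$, then $p\ll_\eps d^{1+\eps}[\Q(j(E)):\Q]^{1/3}$. The result is unconditional, and the exponent of $d$ is optimal. It gives the conjectured nearly linear bound for prime torsion whenever the $j$-invariant has degree $d^{o(1)}$.
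\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $k$ of degree $d$. By Merel's theorem \cite{Mer}, the primes dividing $\#E(k)_{\rm tors}$ are bounded in terms of $d$. In other words, the least degree of a non-cuspidal point on $X_1(p)$ tends to infinity with $p$. Elliptic curves with complex multiplication give sporadic points of degree $O(p)$, and one expects that no point has much smaller degree.

Bourdon, Ejder, Liu, Odumodu and Viray \cite{BELOV} proposed to organize the low degree points of modular curves by the degree of their $j$-invariant. Assuming a strong form of Serre's uniformity conjecture, they control the degrees of all points above $j$-invariants of bounded degree. In this paper we prove a lower bound that assumes no conjecture and allows the degree of the $j$-invariant to grow with the level.

\begin{theorem}\label{thm:Main}
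For every $\eps>0$ there is a constant $c=c(\eps)>0$ such that for every prime $p$ and every non-cuspidal closed point $x\in X_1(p)$,
\[
\deg(x)\ \ge\ c\,\frac{p^{1-\eps}}{[\Q(j(x)):\Q]^{1/3}} .
\]
\end{theorem}

The exponent of $p$ cannot be raised above $1$: for $p\equiv1\pmod 3$ there is a point of degree at most $(p-1)/3$ with $j=0$ \cite{CCS}. In terms of elliptic curves the theorem reads as follows.

\begin{cor}\label{cor:Torsion}
Let $E$ be an elliptic curve over a number field $k$ of degree $d$, and let $d_0=[\Q(j(E)):\Q]$. If $E(k)$ has a point of prime order $p$, then
\[
p\ll_\eps d^{1+\eps}d_0^{1/3}.
\]
\end{cor}

So if $d_0\le d^{\,\vartheta}$, then $p\ll d^{1+\vartheta/3+\eps}$. The exponent is $4/3$ for $\vartheta=1$, and it tends to the optimal value $1$ as $\vartheta\to0$.

The descent of isolated points in \cite{BELOV} rests on showing that degrees grow as much as possible along maps of modular curves. For the map $X_1(p)\to X_0(p)$, which has degree $(p-1)/2$, we obtain an approximate form of this.

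\begin{cor}\label{cor:Fibers}
Above a non-cuspidal closed point of degree $e$ on $X_0(p)$ there are $O_\eps(p^\eps e^{4/3})$ closed points of $X_1(p)$.
\end{cor}

These results fall short of the conjectured bound $p\ll d^{1+\eps}$ for all elliptic curves, because we are unable to remove the factor $d_0^{1/3}$. We treat only prime level, and we do not prove that there are finitely many isolated $j$-invariants of each degree.

\subsection{Prior work}
The best published bound for all elliptic curves that we know of is Oesterl\'e's, $p\le(1+3^{d/2})^2$ \cite[Appendix]{DKSS}. See \cite{Par99} for prime powers, and \cite{Yap} for a recent new proof of Merel's theorem. Polynomial bounds are conjectured in \cite{CCS}. They are known for integral $j$-invariants by Hindry and Silverman \cite{HS}, and with the sharp order of growth for CM curves by Clark and Pollack \cite{CP15}. For $j\in\Q$ see \cite{CP18,Bou}. For fixed $d_0>1$, Bourdon \cite{Bou} deduces polynomial bounds from the conjectured finiteness of isolated $j$-invariants of degree $d_0$.

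Our proof draws on several earlier ideas. Like Merel, we use the winding quotient, whose rank is zero here by Kato \cite{Kato}. In place of formal immersions we use Mumford's inequality for heights \cite{Mum}. This was combined with the winding quotient by Parent \cite{Par18} to bound the height of quadratic points on $X_0(p)$, and that paper is the closest to ours in method. Section~\ref{sec:Large} is in the spirit of \cite{HS}. Section~\ref{sec:Trace} uses Elkies's central curves \cite{Elk} and the mollifiers of analytic number theory. Section~\ref{sec:Det} uses divisors of the type introduced by Vojta \cite{Voj}, in an interpolation determinant as in \cite{Lau}.

\subsection{Outline}
Section~\ref{sec:Background} fixes notation, and Section~\ref{sec:Heights} proves height inequalities that are uniform in the level. We then study a point that violates Theorem~\ref{thm:Main}. In Section~\ref{sec:Large} we show that its height is large. In Section~\ref{sec:Trace} we show that the sum of its conjugates nevertheless has small N\'eron--Tate height, which forces the conjugates to be very close to one another. Section~\ref{sec:Nef} constructs a nef class on the square of the modular curve. With it we show in Section~\ref{sec:Det} that such closeness is possible only when the height is small. Section~\ref{sec:Proof} combines these results.

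\section{Background and notation}\label{sec:Background}

\subsection{Conventions}
We fix $0<\eps\le1/10$, and $p$ is a prime that is large in terms of $\eps$. Implied constants, constants denoted $C$, and the terms $o(1)$ depend at most on $\eps$. We identify a closed point with the set, or the sum, of its geometric points. Unless we say otherwise, $\sum_v$ runs over the places of a number field $k$ of definition, with weights $[k_v:\Q_v]/[k:\Q]$.

\subsection{Modular curves}\label{subsec:Curves}
We use the model of $X_1(p)$ over $\Q$ that classifies pairs $(E,P)$. Let $H$ be a subgroup of the group $(\Z/p\Z)^\times/\pm1$ of diamond operators, and put
\[
X=X_1(p)/H,\qquad \Gamma=\bigl((\Z/p\Z)^\times/\pm1\bigr)/H,\qquad n=\#\Gamma,\qquad m=(p+1)n .
\]
Then $m$ is the degree of $j\colon X\to\mathbb P^1$. All our estimates are uniform in $H$. We use the following standard facts \cite{DR,KM}.
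\begin{enumerate}
\item The genus $g$ of $X$ satisfies $m/13\le g\le m/12$. The $\Gamma$-cover $X\to X_0(p)$ is ramified over at most four points.
\item There are $n$ cusps of width $p$, each of them rational, and $n$ cusps of width $1$. Put $R_v=1$ for finite $v$ and $R_v=1728$ for archimedean $v$. The locus $|j|_v>R_v$ is a disjoint union of open discs $U_{c,v}$, one for each cusp $c$. If $c$ has width $p$ and $v\mid\ell$, then $q^{1/p}$ is a coordinate on $U_{c,v}$ defined over $\Q_\ell$.
\item $X$ has good reduction away from $p$. Its stable reduction at $p$ consists of two components crossing at the supersingular points. So its reduction graph has two vertices, joined by $\gg p$ edges, each of length $O((\log p)/n)$.
\end{enumerate}

\subsection{Hecke correspondences}\label{subsec:Hecke}
For $p\nmid k$ let $T_k$ be the Hecke correspondence on $X$. It has degree $\sigma(k)$, and
\[
T_kT_{k'}=\sum_{t\mid(k,k')}t\an tT_{kk'/t^2}.
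\]
For $p\nmid uv$ we put
\[
T_{u,v}=\an v^{-1}T_{uv},\qquad S_v=T_{1,v}.
\]
These operators act on $J=\operatorname{Jac}(X)$ and commute with their adjoints. Their systems of eigenvalues are those of the weight two newforms $f=\sum a_kq^k$ of level $p$ whose character is trivial on $H$. Given $f$, define $c(u,v)$ for all $u,v\ge1$ by
\begin{equation}\label{eq:cuv}
a_u\overline{a_v}=\sum_{t\mid(u,v)}t\,c(u/t,v/t).
\end{equation}
Then $|c(u,v)|\le(uv)^{1/2+o(1)}$. For $p\nmid uv$, the Hecke relations show that $c(u,v)$ is the eigenvalue of $T_{u,v}$.

If $F$ is a weight two newform of level $N$, then
\begin{equation}\label{eq:FE}
F(i/(Ny))=\eta Ny^2\,\overline{F(iy)}\qquad(y>0)
\end{equation}
for a constant $\eta$ with $|\eta|=1$. By Kato \cite[Corollary 14.3]{Kato}, the factor of $J$ attached to $f$ has rank zero over $\Q$ if $L(f,1)\ne0$. Thus only forms with $L(f,1)=0$ occur in $J(\Q)\otimes\C$.

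\subsection{Heights}\label{subsec:Heights}
Write $h(y)$ for the Weil height of $j(y)$. An isogeny of degree $k$ changes it by at most $12\log k+10$ \cite{Paz}.

We use Zhang's adelic line bundles \cite{Zha93,Zha95}. Let $\Mb=j^*\mathcal O(1)$, with the metric $\|1\|_v=1/\max(1,|j|_v)$. It is nef, its height function is $h$, and $\Mb^2=0$. Put $\mu_v=c_1(\Mb)_v/m$. Let $g_v(y,y')$ be the symmetric Green's function of $\mu_v$, normalized so that it tends to $+\infty$ on the diagonal and $\int g_v(y,\cdot)\,d\mu_v=0$. It defines a metric on $\mathcal O(\Delta)$, where $\Delta\subset X\times X$ is the diagonal. By restriction we get an adelic line bundle $\overline y$ for each $y\in X(\Qbar)$.

We send a point $y$ to the class of $y-M/m$ in $J(\Qbar)\otimes\R$, and extend linearly to divisors. Cusps go to $0$, by Manin--Drinfeld. Let $\an{\ ,\ }$ be the N\'eron--Tate pairing for twice the theta divisor, with norm $|\cdot|$. The Hodge index theorem \cite{Zha93,YZ} says that if $\overline N$ and $\overline N'$ are integrable of degree zero, then $\overline N^2\le-|N|^2$, and $\overline N\cdot\overline N'=-\an{N,N'}$ if one of the two is flat. Applying this to the flat bundles $\overline y-\Mb/m$ gives
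\begin{equation}\label{eq:iota}
\iota(y,y'):=\overline y\cdot\overline y'=\frac{h(y)+h(y')}m-\an{y,y'} .
\end{equation}
This is the height of $(y,y')$ with respect to $\mathcal O(\Delta)$. For $y\ne y'$ it equals $\sum_vg_v(y,y')$.

\section{Height inequalities on $X$}\label{sec:Heights}

\subsection{Mumford's inequality}

\begin{prop}\label{prop:Mumford}
There are constants $b_v\ge0$ with $\sum_vb_v\ll(\log p)/m$ such that $g_v\ge-b_v$ everywhere. In particular, for $y\ne y'$,
\[
\an{y,y'}\le\frac{h(y)+h(y')+C\log p}{m}.
\]
\end{prop}

\begin{proof}
In each variable, $g_v$ is superharmonic outside the support of $\mu_v$. So it is enough to bound $g_v$ from below when both variables lie in this support. At a prime of good reduction the support is one point, and $b_v=0$. At $p$ it consists of the two vertices of the reduction graph. There $|g_v|$ is at most the effective resistance between the vertices, which is $O((\log p)/(np))$.

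Let $v$ be archimedean. Let $K_t$ be the heat kernel of the modular orbifold, whose area is $V=\pi m/3$, and let
\[
G=2\pi\int_0^\infty(K_t-1/V)\,dt
\]
be its hyperbolic Green's function. The measure $\mu_v$ is pulled back from level one. Hence $\int G(z,\cdot)\,d\mu_v$ is $1/m$ times the corresponding function of level one, and
\begin{equation}\label{eq:gG}
g_v(z,w)=G(z,w)+O\Bigl(\frac{\log(2+\mathsf y(z))+\log(2+\mathsf y(w))}m\Bigr).
\end{equation}
Here $\mathsf y(z)$ is the largest imaginary part in the $\mathrm{SL}_2(\Z)$-orbit of $z$.

On the support $|j|=1$, the function $\mathsf y$ is bounded, and $K_1(z,z)\ll1$ by comparison with level one. Selberg's bound $\lambda_1\ge3/16$ \cite{Sel} then gives $|K_t-1/V|\ll e^{-3t/16}$ for $t\ge1$. We use this for $t\ge6\log m$, and $K_t\ge0$ for smaller $t$. This gives $G\ge-C(\log p)/m$.
\end{proof}

\subsection{Several variables}
For a nonzero section $\Psi$ of $M^{k_1}\boxtimes\dots\boxtimes M^{k_N}$ on $X^N$, put $h(\Psi)=\sum_v\log\sup\|\Psi\|_v$.

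\begin{lemma}\label{lem:Several}
Suppose that $\operatorname{div}\Psi=\sum_{i<i'}o_{ii'}\Delta_{ii'}+Z$, where the $\Delta_{ii'}$ are the diagonals, $o_{ii'}\ge0$, and $Z$ is effective. If $(y_1,\dots,y_N)\in X^N(\Qbar)$ is not on $Z$, then
\[
\sum_{i<i'}o_{ii'}\,\iota(y_i,y_{i'})\le\sum_ik_i\bigl(h(y_i)+C\log p\bigr)+h(\Psi).
\]
The points $y_i$ need not be distinct.
\end{lemma}

\begin{proof}
Let $\Phi_v=\log\|\Psi\|_v+\sum o_{ii'}g_v(y_i,y_{i'})$. This is the logarithm of the norm of a section with divisor $Z$. So at our point
\[
\sum_v\Phi_v=\sum o_{ii'}\iota(y_i,y_{i'})-\sum k_ih(y_i).
\]
As a function of $y_i$ alone, $\Phi_v$ is either identically $-\infty$ or equal to $\int\Phi_v\,d\mu_v(y_i)-\sum_zg_v(y_i,z)$, where $z$ runs over at most $k_im$ points. Hence
\[
\Phi_v\le\int\Phi_v\,d\mu_v(y_i)+k_imb_v .
\]
Apply this to each variable in turn. The Green's functions integrate to zero, so $\Phi_v\le\log\sup\|\Psi\|_v+mb_v\sum k_i$. Now sum over $v$.
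\end{proof}

\subsection{Comparing the two heights}

\begin{lemma}\label{lem:Compare}
If $y\in X(\Qbar)$ has $h(y)\ge p(\log p)^2$, then $|y|^2\ge h(y)/8$.
\end{lemma}

\begin{proof}
Let $\Tb$ be the nef adelic line bundle of degree $2g$ whose height function is $|y|^2$, and put $\theta_v=c_1(\Tb)_v$. At a finite place $\theta_v$ is supported on the reduction graph \cite{Zha93}, where $|j|_v\le1$.

At an archimedean place $\theta_v$ is a constant multiple of the Bergman form. We claim that it is bounded by a constant times the hyperbolic area form, and decays exponentially in $\mathsf y/w$ in a cusp of width $w$. For $\mathsf y\le2w$, a hyperbolic unit ball covers its image a bounded number of times, and the claim follows from the mean value inequality on that ball. For $\mathsf y>2w$ it follows from the mean value inequality on the $q^{1/w}$-disc.

Since $\Tb$ has height zero at the cusps, we deduce that
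\[
\Tb\cdot\Mb=\sum_v\int\log^+|j|_v\,d\theta_v\ll m\log p .
\]
We also have
\[
\sum_v\int g_v(y,\cdot)\,d\theta_v\le C\bigl(p\log p+\log(2+h(y))\bigr).
\]
Indeed, the good primes contribute $0$. At $p$, the function $g_v(y,\cdot)$ is bounded on the graph by its diameter, which is $O((\log p)/n)$. At infinity we bound $\theta_v$ by the area form, using $g_v+b_v\ge0$, and apply \eqref{eq:gG}.

Let $\overline N=\Tb-(2g/m)\Mb$. Its class $N$ is $\Gamma$-invariant, and
\[
|N|^2\le-\overline N^2\le(4g/m)\,\Tb\cdot\Mb\ll m\log p .
\]
The $n$ points $\an ay$ are distinct, so Proposition~\ref{prop:Mumford} gives $|\sum_a\an ay|^2\le n|y|^2+3n^2h(y)/m$. By Cauchy--Schwarz, $\an{y,N}^2\ll(|y|^2+h(y))\,p\log p$. Finally,
\[
|y|^2+\sum_v\int g_v(y,\cdot)\,d\theta_v=\overline y\cdot\Tb=\frac{2g}mh(y)-\an{y,N}+\frac{\Mb\cdot\Tb}m .
\]
The last term is nonnegative and $2g/m\ge2/13>1/8$, so the lemma follows.
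\end{proof}

\section{Points of small degree have large height}\label{sec:Large}

\begin{theorem}\label{thm:Large}
Let $D\in X$ be a non-cuspidal closed point of degree $e\le3np^{-\eps}$ and height $h_0$. If its $j$-invariant is not an algebraic integer, then $h_0\gg m/e$.
\end{theorem}

\begin{proof}
In this proof $v$ runs over the places of $\Q$, and we fix embeddings $\Qbar\to\C_v$. For a cusp $c$ of width $w_c$ put
\[
\lambda_c=\frac1{w_c}\sum_v\ \sum_{y\in D\cap U_{c,v}}\log\frac{|j(y)|_v}{R_v}.
\]
By the definition of the height,
\begin{equation}\label{eq:lambdaLower}
\sum_cw_c\lambda_c\ge e(h_0-\log1728).
\end{equation}
The function $g_v(\cdot,c)-w_c^{-1}\log(|j|_v/R_v)$ is harmonic on $U_{c,v}$ and at least $-b_v$ on the boundary, so it is at least $-b_v$ on $U_{c,v}$. Outside this disc we have $g_v(\cdot,c)\ge-b_v$. Moreover $\iota(y,c)=h_0/m$ for $y\in D$, by \eqref{eq:iota}. Hence every Galois-stable set $\mathfrak c$ of cusps satisfies
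\begin{equation}\label{eq:lambdaUpper}
\sum_{c\in\mathfrak c}\lambda_c\le\#\mathfrak c\cdot\frac{e(h_0+C\log p)}m .
\end{equation}

Suppose that $D$ meets $U_{c,\ell}$ for a prime $\ell$ and a cusp $c$ of width $p$. The product of the values of $q^{1/p}$ on $D\cap U_{c,\ell}$ lies in $\ell\Z_\ell$, so $\lambda_c\ge\log2$. Then \eqref{eq:lambdaUpper} with $\mathfrak c=\{c\}$ gives $h_0\gg m/e$.

We show that the remaining case cannot occur. In that case $\lambda_c\ne0$ for at most $e$ cusps of width $p$. So \eqref{eq:lambdaLower} and \eqref{eq:lambdaUpper} give
\[
h_0-\log1728\le\frac{pe+n}m\,(h_0+C\log p).
\]
Since $(pe+n)/m\ll p^{-\eps}$, we get $h_0\ll1$. As $j$ is not integral, $D$ meets the disc of a cusp of width $1$ at some prime. Thus the sum of $\lambda_c$ over the cusps of width $1$ is at least $\log2$. But by \eqref{eq:lambdaUpper} this sum is $O(e(\log p)/p)=o(1)$.
\end{proof}

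\section{The sum of the conjugates has small height}\label{sec:Trace}

\begin{definition}
Let $E/\Qbar$ be a non-CM elliptic curve. Consider the conjugates of $j(E)$ that are joined to $E$ by a cyclic isogeny of degree prime to $p$. We say that $E$ is \emph{central} if the degrees of these isogenies are squarefree and distinct, and form a subgroup $\Sigma$ of $\Q^\times/\Q^{\times2}$.
\end{definition}

\begin{theorem}\label{thm:Trace}
Assume that $\#H\le p^{1-\eps}$. Let $D\in X$ be a closed point of degree $e\le p$ and height $h_0\ge p$, attached to a central non-CM elliptic curve. Suppose that the closed points $\an aD$, $a\in\Gamma$, are distinct. Then
\[
|D|^2\le p^{\eps/2}\,\frac{e^2h_0}n .
\]
\end{theorem}

We keep these hypotheses for the whole section, and put
\[
\alpha=\eps/30,\qquad R=p^\alpha,\qquad \kappa=3e^2h_0/m .
\]
Mumford's inequality bounds $\an{TD,D}$ from above for every effective correspondence $T$. If a positive combination of correspondences kills $D$, then each of its terms is also bounded from below. We construct such combinations in Section~\ref{subsec:Relation}, apply them in Section~\ref{subsec:Tail}, and prove the theorem in Section~\ref{subsec:ProofTrace}.

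\subsection{The defect of a correspondence}\label{subsec:Defect}
For $T=\an aT_k$, let $\nu(T)$ be the multiplicity of $D$ in the divisor $TD$, and let $\deg^*T=\sigma(k)(1+\log k)$. Put
\[
\delta(T)=\nu(T)|D|^2+\kappa\deg^*T-\an{TD,D}.
\]
The divisor $TD-\nu(T)D$ is effective and disjoint from $D$, so $\delta(T)\ge0$ by Proposition~\ref{prop:Mumford}.

We extend $\nu$, $\deg^*$ and $\delta$ linearly to formal combinations of the $\an aT_k$, which we order coefficientwise. All three functions are increasing, and for $T\ge0$ we have
\begin{equation}\label{eq:TwoSided}
-\an{TD,D}\le\delta(T),\qquad|\an{TD,D}|\le\nu(T)|D|^2+\kappa\deg^*T+\delta(T).
\end{equation}
The combinations below are infinite, but their coefficients decay exponentially. The terms with $k>p^5$ contribute $O(p^{-100}(|D|^2+\kappa))$, and we ignore them.

Put $\nu_k=\sum_{a\in\Gamma}\nu(\an aT_k)$. Since the $\an aD$ are distinct, $\nu_k$ is at most the number of subgroups of $E$ of order $k$ whose quotient is a conjugate of $E$. So $\nu_k\le1$, and $\nu_k=0$ unless $k=st^2$ with $s\in\Sigma$. The group $\Sigma$ has rank $\rho\le\log_2p$. Hence there are $\rho$ primes $\ell_i$ such that an element of $\Sigma$ is determined by which $\ell_i$ divide it. Therefore
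\begin{equation}\label{eq:Coincidences}
\sum_k\nu_kk^{-3/4}\le\zeta(3/2)\prod_{i\le\rho}(1+\ell_i^{-3/4})\le p^{o(1)} .
\end{equation}

\begin{lemma}\label{lem:Cosets}
If $R\le B\le p^{\eps/2}$, then each coset of $H$ contains at most $B^{1-\eps/3}$ integers of $[1,B]$.
\end{lemma}

\begin{proof}
Suppose a coset contains $N$ of them, and let $k$ be the largest integer with $B^k<p$. By the divisor bound, their $k$-fold products take at least $N^kp^{-o(1)}$ values. These are integers below $p$ lying in a single coset, so $N^k\le p^{1-\eps+o(1)}$. Since $B^k\ge p^{1-\eps/2}$, the claim follows.
\end{proof}

\subsection{A relation with positive coefficients}\label{subsec:Relation}
Let $\beta(\xi)=\xi/(\exp(\xi)-1)$. This function is positive and decreasing on $(0,\infty)$. For $p^{-1}\le U,V\le p^2$ put
\[
Z(U,V)=\sum_{p\nmid uv}\beta\Bigl(\frac{2\pi u}U+\frac{2\pi v}V\Bigr)\frac{T_{u,v}}{uv},\qquad Z^+(U,V)=Z(U,V)+Z(p/V,p/U).
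\]
Note that $\deg^*Z(U,V)\le p^{o(1)}UV$.

\begin{prop}\label{prop:Relation}
If $p^{0.9}\le UV\le p^{1.1}$, then $|Z^+(U,V)D|\le p^{-2/5}|D|$.
\end{prop}

\begin{proof}
The class of $D$ lies in $J(\Q)\otimes\R$. So it suffices to bound the eigenvalue of $Z^+(U,V)$ on a newform $f$ with $L(f,1)=0$. Put $G(y_1,y_2)=y_1y_2f(iy_1)\overline{f(iy_2)}$ and
\[
I(y_1,y_2)=\int_{y_1}^\infty G(y,y_2)\frac{dy}y+\int_{y_2}^\infty G(y_1,y)\frac{dy}y .
\]
By \eqref{eq:FE}, $G(y_1,y_2)=G(1/(py_2),1/(py_1))$. Since $L(f,1)=0$, both integrals vanish when they are taken over $(0,\infty)$. Hence
\[
I(y_1,y_2)+I(1/(py_2),1/(py_1))=0 .
\]
Write $\xi=2\pi(uy_1+vy_2)$. Integrating term by term and using \eqref{eq:cuv}, we find
\[
4\pi^2I(y_1,y_2)=\sum_{u,v}\frac{a_u\overline{a_v}}{uv}\,\xi\exp(-\xi)=\sum_{u,v}\frac{c(u,v)}{uv}\,\beta(\xi).
\]
Take $y_1=1/U$ and $y_2=1/V$. The eigenvalue of $Z^+(U,V)$ is then minus the sum of the terms with $p\mid uv$. These contribute at most $p^{-1+o(1)}\max(UV,p^2/UV)^{1/2}\le p^{-2/5}$.
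\end{proof}

\subsection{Long sums of Hecke operators}\label{subsec:Tail}

\begin{prop}\label{prop:Tail}
There is a $\theta=\theta(\eps)>0$ such that for all $a\in\Gamma$,
\[
\sum_{\substack{R^2<v\le p^{1+11\alpha}\\ p\nmid v}}\frac{|\an{\an aS_vD,D}|}v\ll p^{-\theta}|D|^2+p^{1+14\alpha}\kappa .
\]
\end{prop}

\begin{proof}
By \eqref{eq:TwoSided} and \eqref{eq:Coincidences}, it suffices to bound the sum of $\delta(\an aS_v)/v$ over $V/2<v\le V$, for each $V$ with $R^2\le V\le2p^{1+11\alpha}$. Put $U=\max(1,p/V)$. Let $\sum'$ denote a sum over the two pairs $(U',V')=(U,V)$ and $(U',V')=(p/V,p/U)$. In both pairs $V'\ge R^2$. Write
\[
\beta(u,v)=\beta(2\pi u/U'+2\pi v/V'),\qquad Z^+=Z^+(U,V).
\]

Let $r\in[R,2R]$ be prime. The product $T_rT_{u,v}$ equals $\an rT_{u,rv}$ plus a second term. This term is $rT_{u,v/r}$ if $r\mid v$, it is $r\an rT_{u/r,v}$ if $r\mid u$ and $r\nmid v$, and it is zero otherwise. Therefore
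\[
T_rZ^+=Z^+-B_r+\an r(Z'_r+Z''_r),
\]
where
\[
B_r=\sum\nolimits'\bigl(Z(U',V')-Z(U',V'/r)\bigr),\qquad
Z'_r=\sum\nolimits'\sum_{p\nmid uv}\beta(u,v)\frac{T_{u,rv}}{uv},
\]
and $0\le Z''_r\le Z^+$. We have $B_r\ge0$, and the coefficient of $S_v$ in $B_r$ is $\gg1/v$ for $V/2<v\le V$. So it is enough to bound $\delta(\an aB_r)$ for a single $r$. By Proposition~\ref{prop:Relation} and \eqref{eq:TwoSided},
\begin{equation}\label{eq:Br}
\delta(\an aB_r)\le\nu(\an aB_r)|D|^2+\kappa\deg^*B_r+\delta\bigl(\an{ar}(Z'_r+Z''_r)\bigr)+p^{-1/3}|D|^2 .
\end{equation}
The coefficient of $T_{u,v}$ in $B_r$ is $O((v/R)^{1/8}/(uv))$. Hence $\nu(\an aB_r)\le R^{-1/8}p^{o(1)}$, by \eqref{eq:Coincidences}. Also $\deg^*B_r\le p^{1+12\alpha}$. It remains to choose $r$ so that the third term of \eqref{eq:Br} is small.

Put $Z^*=\sum'Z^+(U',2RV')$ and $K_0=R^{\eps/12}$. Then $\deg^*Z^*\le p^{1+12\alpha+o(1)}$. Call $b\in\Gamma$ \emph{bad} if $\nu(\an bT_{u,v})>0$ for some $u,v$ with $uv\le K_0$, and \emph{good} otherwise. There are at most $K_0^2$ bad elements, and \eqref{eq:Coincidences} gives
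\[
\sum_{b\text{ good}}\nu(\an bZ^*)\le K_0^{-1/4}p^{o(1)} .
\]
By Lemma~\ref{lem:Cosets}, $ar$ is good for $\gg R/\log R$ primes $r\in[R,2R]$.

The coefficient of $T_{u,v}$ in $Z'_r$ is zero unless $r\mid v$, and it is at most $2R$ times the corresponding coefficient in $Z^*$. An integer $v\le p^5$ has $O(1)$ prime factors in $[R,2R]$. Hence $\sum_r(Z'_r+Z''_r)\le CRZ^*$. For each $b$, Proposition~\ref{prop:Relation} gives
\[
\delta(\an bZ^*)\le\nu(\an bZ^*)|D|^2+\kappa\deg^*Z^*+2p^{-2/5}|D|^2 .
\]
Now group the primes $r$ according to $b=ar$, which takes at most $R$ values. We obtain
\[
\sum_{ar\text{ good}}\delta\bigl(\an{ar}(Z'_r+Z''_r)\bigr)\le Rp^{o(1)}\bigl(K_0^{-1/4}|D|^2+p^{1+13\alpha}\kappa\bigr).
\]
The prime $r$ with the smallest term has the required property.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Trace}}\label{subsec:ProofTrace}
Let $W(U)=\sum_{p\nmid v}\exp(-2\pi v/U)S_v/v$. If $L(f,1)=0$, then by \eqref{eq:FE},
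\[
\sum_v\frac{a_v}v\exp(-2\pi v/U)=-2\pi\int_0^{1/U}f(iy)\,dy\ll\exp(-U/p)\qquad(U\ge p).
\]
The terms with $p\mid v$ contribute at most $p^{-1+o(1)}U^{1/2}$. Hence $|W(U)D|\le p^{-2/5}|D|$ for $p^{1+\alpha}\le U\le p^{1.1}$.

Let $\sum_iN_ii^{-z}=\prod_{\ell\ne p}(1-S_\ell\ell^{-z}+\an\ell^{-1}\ell^{1-2z})$ be the formal inverse of $\sum_vS_vv^{-z}$. Take $K=R^8$ and $U=p^{1+10\alpha}$. Then
\[
\sum_{i\le K}\frac{N_i}i\,W(U/i)=\sum_w\frac{P_w}w\exp(-2\pi w/U),\qquad P_w=\sum_{i\mid w,\ i\le K}N_iS_{w/i},
\]
and this operator sends $D$ to a vector of norm at most $p^{-1/3}|D|$. We have $P_1=1$, and $P_w=0$ for $1<w\le K$. In general $P_w$ is a combination of the operators $k\an k^{-1}S_{w/k^2}$ with $k\le K$, and the coefficients are at most $w^{o(1)}$ in absolute value. Therefore
\[
|D|^2\le p^{o(1)}\sum_{k\le K}\ \sum_{K/k^2<v\le p^{1+11\alpha}}\frac{|\an{\an k^{-1}S_vD,D}|}{kv}.
\]
Proposition~\ref{prop:Tail} bounds the terms with $v>R^2$.

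In the other terms $k>R^3$. Put $Z_0=Z^+(\sqrt p,\sqrt p)$. The coefficient of $S_v$ in $Z_0$ is $\gg1/v$ for $v\le R^2$. So \eqref{eq:TwoSided} and Proposition~\ref{prop:Relation} give
\[
\sum_{v\le R^2}\frac{|\an{\an k^{-1}S_vD,D}|}v\ll\bigl(\nu(\an k^{-1}Z_0)+p^{-2/5}\bigr)|D|^2+p^{1+o(1)}\kappa .
\]
By Lemma~\ref{lem:Cosets}, the sum of $1/k$ over the $k\in(R^3,K]$ in one coset of $H$ is $O(R^{-\eps})$. By \eqref{eq:Coincidences}, $\sum_b\nu(\an bZ_0)\le p^{o(1)}$. Altogether
\[
|D|^2\le o(1)\,|D|^2+p^{1+14\alpha+o(1)}\kappa .
\]
Since $15\alpha=\eps/2$, this proves the theorem. \qed

\section{A nef class on $X\times X$}\label{sec:Nef}

Let $A=M\boxtimes M$.

\begin{theorem}\label{thm:Nef}
If $1\le s\le p^{3/4}$ and $s(1+s/\sqrt p)\le np^{-\eps/2}$, then $A-s\Delta$ is nef.
\end{theorem}

Let $Y\subset X\times X$ be an irreducible curve over $\Qbar$, and let $a$ be the sum of its degrees over the two factors. Then $A\cdot Y=ma$, so we must show that $Y\cdot\Delta\le ma/s$. The idea is that a curve that meets $\Delta$ too often also meets the correspondences $T_{\ell,\ell}$ too often.

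\subsection{Hecke curves}
The inequality is clear for $\Delta$ and for the fibers. The graph of a nontrivial element of $\Gamma$ has $Y\cdot\Delta\le4n$, which is small enough.

Suppose next that $Y$ is a component of $\an bT_k^{\rm cyc}$, where $T_k^{\rm cyc}$ is the correspondence of cyclic $k$-isogenies, $p\nmid k$, and $1<k\le p^{1.8}$. In this range the Eichler--Selberg formula for $\Gamma_0(p)$ gives
\[
\operatorname{Tr}T_k=\frac{p+1}{12}\,\mathbf 1_{k\text{ square}}+O(k^{1+o(1)}).
\]
The main terms cancel in $T_k^{\rm cyc}=\sum_{t^2\mid k}\mu(t)T_{k/t^2}$. So by the Lefschetz formula, $T_k^{\rm cyc}$ has $O(k^{1+o(1)})$ fixed points on $X_0(p)$. Hence $Y\cdot\Delta\le p^{o(1)}nk\le ma/s$.

We may therefore assume that
\[
I_{u,v}:=Y\cdot T_{u,v}\ge0\qquad\text{for all }u,v\le p^{0.9}.
\]

\subsection{An upper bound for intersection numbers}
If $T$ is a combination of Hecke correspondences whose eigenvalues are at most $\tau$ in absolute value, then the Lefschetz formula gives
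\begin{equation}\label{eq:Lefschetz}
Y\cdot T=a\deg T+O(ga\tau).
\end{equation}
For $t\ge2$ put
\[
k_t(\xi)=\sum_{i\ge1}i\bigl(t^{-2}\exp(-i\xi/t)-t^2\exp(-i\xi t)\bigr)=\frac{\phi(\xi/t)-\phi(\xi t)}{\xi^2},\qquad\phi(\xi)=\frac{(\xi/2)^2}{\sinh^2(\xi/2)}.
\]
The function $\phi$ is decreasing, so $k_t>0$. Moreover $k_t(\xi)\gg t^{-2}$ for $\xi\le4\pi t$, and $k_t(\xi)\ll\xi^{-2}\exp(-\xi/2t)$ for all $\xi$. For $t=2$ we also have $k_2(\xi)\ll\exp(-\xi/4)$.

\begin{lemma}\label{lem:Box}
If $2\sqrt p\le B\le p^{0.85}$, then $\sum_{u,v\le B}I_{u,v}\le p^{o(1)}aB^4$.
\end{lemma}

\begin{proof}
By \eqref{eq:FE}, the function $y^2|f(iy)|^2$ takes the same value at $y=1/(t\sqrt p)$ and at $y=t/\sqrt p$. By \eqref{eq:cuv}, this says that every newform $f$ satisfies
\[
\sum_{u,v}c(u,v)\,k_t\bigl(2\pi(u+v)/\sqrt p\bigr)=0 .
\]
Take $t=B/\sqrt p$, and truncate the sum at $u,v\le p^{0.9}$, which makes a negligible error. The corresponding positive combination of the $T_{u,v}$ has degree at most $p^{1+o(1)}B^2$. Its coefficients are $\gg p/B^2$ for $u,v\le B$. Now apply \eqref{eq:Lefschetz}.
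\end{proof}

\begin{lemma}\label{lem:Diagonal}
Let $Q$ be an odd prime with $B:=Q\sqrt p\le p^{0.8}$. Then
\[
\sum_{u\le B,\ Q\nmid u}I_{u,u}\le p^{o(1)}aB^4/Q .
\]
\end{lemma}

\begin{proof}
Let $\psi$ be a nontrivial character modulo $Q$. Then $f\otimes\psi$ is a newform of level $pQ^2$. Put $\xi=2\pi(u+v)/B$. The argument of Lemma~\ref{lem:Box}, applied to $f\otimes\psi$ with $t=2$, gives
\[
\sum_{Q\nmid uv}c(u,v)\,\psi(u)\overline{\psi(v)}\,\bigl(k_2(\xi)-Qk_2(Q\xi)\bigr)=0 .
\]
Summing over $\psi$ replaces $\psi(u)\overline{\psi(v)}$ by $(Q-1)\mathbf 1_{u\equiv v\,(Q)}-1$. Truncate at $u,v\le p^{0.85}$. The degree of the resulting combination is at most $p^{o(1)}B^4$ in absolute value. So \eqref{eq:Lefschetz} gives
\[
(Q-1)\sum_{\substack{u\equiv v\,(Q)\\Q\nmid uv}}I_{u,v}k_2(\xi)\le\sum_{u,v}I_{u,v}k_2(\xi)+Q^2\sum_{u,v}I_{u,v}k_2(Q\xi)+p^{o(1)}aB^4 .
\]
We apply Lemma~\ref{lem:Box} to dyadic ranges. It bounds the first term on the right by $p^{o(1)}aB^4$, and the second by $p^{o(1)}aQ^2p^2\le p^{o(1)}aB^4$. On the left we keep only the terms with $u=v\le B$.
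\end{proof}

\subsection{Proof of Theorem~\ref{thm:Nef}}
Let $\ell\ne p$ be prime. By the Eichler--Shimura congruence, the divisor $T_{\ell,\ell}$ reduces modulo $\ell$ to $\Phi+\Phi^t+\ell\Delta$, where $\Phi$ is the graph of $\an\ell^{-1}\mathrm{Frob}_\ell^2$. The reduction of $Y$ contains $\Phi$ at most $a/\ell^2$ times, and $\Phi^2=(2-2g)\ell^2$. So its intersection number with $\Phi$ is at least $-2ga$. The same holds for $\Phi^t$. Since intersection numbers are preserved by reduction,
\[
I_{\ell,\ell}\ge\ell\,(Y\cdot\Delta)-4ga .
\]

Suppose that $Y\cdot\Delta>ma/s$. Choose an odd prime $Q\ll1+s/\sqrt p$ with $B=Q\sqrt p\ge2s$. Then $I_{\ell,\ell}\ge Bma/(4s)$ for every prime $\ell\in[B/2,B]$. Lemma~\ref{lem:Diagonal} gives $B^2m/s\le p^{o(1)}B^4/Q$, that is, $n\le p^{o(1)}sQ$. This contradicts the hypothesis. \qed

\section{An upper bound for the height}\label{sec:Det}

\begin{theorem}\label{thm:Upper}
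Let $D\in X$ be a closed point of degree $e$ and height $h_0\ge p(\log p)^2$, such that the closed points $\an aD$, $a\in\Gamma$, are distinct. Let $t$ be an integer with $1\le t\le\min(e,p/e)$. Suppose that $A-100e\Delta$ is nef and that $t|D|^2\le eh_0/100$. Then
\[
h_0\ll\frac{e\,p\log p}{t^2}.
\]
\end{theorem}

We put $s=100e$ and $\mathcal V=H^0(X_{\Qbar},M^3)$.

\subsection{Sections of small height}
Multiplication by the cube of the discriminant form identifies $\mathcal V$ with the space of modular forms of weight $36$ on $X$. This space has a basis $\{F_i\}$ consisting of normalized newforms, Eisenstein series, and the forms $F(z)$ and $F(pz)$ for $F$ a normalized eigenform of level one.

The expansions of these forms at the cusps are given by Atkin--Lehner theory \cite{AL}. At every cusp, the coefficients become algebraic integers after multiplication by one integer of size at most $p^C$. All conjugates of the $k$th coefficient are $O((p(k+1))^C)$. By the $q$-expansion principle at the finite places, and by summing the expansions at infinity, we get
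\begin{equation}\label{eq:Basis}
\sum_v\log^+\max_i\sup\|F_i\|_v\ll\log p .
\end{equation}

A section $\sum c_{ii'}F_i\otimes F_{i'}$ of $3A$ vanishes to order $s$ along $\Delta$ if and only if
\[
\sum_{i,i'} c_{ii'}\,F_i\cdot\Bigl(q\frac d{dq}\Bigr)^kF_{i'}=0\qquad(0\le k<s).
\]
If the earlier series vanish, then the $k$th one is a modular form of weight $72+2k$. So it is determined by its first $O(ms)$ coefficients. Thus $H^0(3A-s\Delta)$ is cut out of $\mathcal V\otimes\mathcal V$ by $N_1=O(ms^2)$ independent linear equations, each of logarithmic height $O(s\log p)$.

\subsection{Separating jets}
Let $P=\sum_{a\in\Gamma}\an aD$, which is a reduced divisor of degree $ne$.

\begin{lemma}\label{lem:Jets}
The space $H^0(3A-s\Delta)$ surjects onto the sections of $3A-s\Delta$ on the finite scheme $tP\times tP$.
\end{lemma}

\begin{proof}
Let $P_1=P\times X$ and $P_2=X\times P$. By the Koszul resolution, it is enough to show that $3A-s\Delta-i_1tP_1-i_2tP_2$ has no higher cohomology for $i_1,i_2\in\{0,1\}$. Subtracting the canonical class $K$ leaves
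\[
(A-s\Delta)+(A-i_1tP_1-i_2tP_2)+(A-K).
\]
This class is ample, since $A-s\Delta$ is nef, $tne\le m$ and $2g-2<m$. So Kodaira vanishing applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Upper}}
Put
\[
\Omega=\sum_{x\ne x'\in D}\iota(x,x'),\qquad\omega=-\iota(x,x)\quad(x\in D),
\]
where the sum is over ordered pairs. By \eqref{eq:iota} and Lemma~\ref{lem:Compare}, we have $\omega>0$ and
\begin{equation}\label{eq:Omega}
\Omega\ge e|x|^2-|D|^2\ge eh_0/9,\qquad e\omega\le\Omega+|D|^2 .
\end{equation}
In particular $e\ge2$.

For $a\in\Gamma$, $x\in D$ and $1\le k\le t$, introduce two variable points $y_{a,x,k}$ and $y'_{a,x,k}$ of $X$. Consider the matrix whose columns are indexed by the products $F_i\otimes F_{i'}$, and which has rows of two kinds. There are $N_1$ constant rows, given by the equations of $H^0(3A-s\Delta)$. There are also $N_2=ne(e-1)t^2$ rows
\[
\bigl(F_i(y_{a,x,k})\,F_{i'}(y'_{a,x',k'})\bigr)_{i,i'},\qquad a\in\Gamma,\quad x\ne x',\quad1\le k,k'\le t .
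\]
Let $\mathbf y$ be the point at which $y_{a,x,k}=y'_{a,x,k}=\an ax$ for all indices.

Replace, for a moment, the $t^2$ rows attached to $(a,x,x')$ by the Taylor coefficients at $(\an ax,\an ax')$ of order less than $t$ in each variable. By Lemma~\ref{lem:Jets}, the rows are then linearly independent. Choose $N_1+N_2$ columns on which their determinant is nonzero, and let $\Psi$ be the determinant of the original matrix on these columns.

Then $\Psi$ is a section of $M^{3(e-1)t}$ in each of the $2net$ variables. By \eqref{eq:Basis},
\[
h(\Psi)\le C(ms^3+ne^2t^2)\log p .
\]
For each $a\in\Gamma$, the section $\Psi$ vanishes along the following diagonals.
\begin{enumerate}
\item Along $y_{a,x,k}=y_{a,x,k'}$, with $k\ne k'$, it vanishes to order at least $(e-1)t$, because that many pairs of rows coincide.
\item Along $y_{a,x,k}=y_{a,x',k'}$, with $x\ne x'$, it vanishes to order at least $(e-2)t$, for the same reason.
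\item Along $y_{a,x,k}=y'_{a,x',k'}$, with $x\ne x'$, it vanishes to order at least $s$. Indeed, the corresponding row vanishes to that order modulo the constant rows.
\end{enumerate}
Statements (1) and (2) hold for the variables $y'$ as well. Only the diagonals of type (1) pass through $\mathbf y$. If we divide $\Psi$ by their local equations, raised to the power $(e-1)t$, then the value at $\mathbf y$ is, up to sign, the determinant of Taylor coefficients. This is nonzero by our choice of columns. So Lemma~\ref{lem:Several} applies at $\mathbf y$.

All $a\in\Gamma$ contribute equally, and after dividing by $n$ we obtain
\[
-e(e-1)t^2(t-1)\,\omega+(e-2)t^3\,\Omega+st^2\,\Omega\le6e^2t^2(h_0+C\log p)+h(\Psi)/n .
\]
The first two terms nearly cancel. By \eqref{eq:Omega}, the left side is at least
\[
t^2\bigl((s-t)\Omega-et|D|^2\bigr)\ge10e^2t^2h_0 .
\]
The right side is at most $7e^2t^2h_0+Ce^3p\log p$. This proves the theorem. \qed

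\section{Proof of Theorem~\ref{thm:Main}}\label{sec:Proof}

We first compare $\Q(j(x))$ with the residue field of the image of $x$ on $X_0(p)$, and then reduce to the case of a central curve.

\begin{lemma}\label{lem:Lines}
Let $x=[(E,P)]\in X_1(p)$ be a non-CM point of degree $d<(p-1)/5$. Then its image on $X_0(p)$ has degree at most $2[\Q(j(x)):\Q]$.
\end{lemma}

\begin{proof}
Let $G\subset\mathrm{PGL}_2(\F_p)$ be the image of the absolute Galois group of $\Q(j(x))$. We must show that the $G$-orbit of the line spanned by $P$ has at most two elements. It has at most $d<p$ elements.

If $p\mid\#G$, then $G$ either is transitive on lines, or fixes one line and permutes the other $p$ transitively. So our orbit has one element.

Suppose that $p\nmid\#G$. Over $\Q(x)$, the action on $E[p]$ has diagonal characters $1$ and the cyclotomic character. Hence the stabilizer of our line contains an element of order at least $(p-1)/d>5$. By Dickson's classification $G$ is cyclic or dihedral, and it preserves the pair of lines fixed by this element.
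\end{proof}

\begin{lemma}[{following \cite{Elk}}]\label{lem:Central}
Every non-CM elliptic curve $E$ over $\Q(j(E))$ has an isogeny to a central curve that is defined over $\Q(j(E))$ and has degree prime to $p$.
\end{lemma}

\begin{proof}
Consider the $j$-invariants joined to $E$ by isogenies of degree prime to $p$. They form the restricted product, over $\ell\ne p$, of the trees of $\ell$-isogenies. The stabilizer of this set in $\Gal(\Qbar/\Q)$ acts on each tree. The orbit of $j(E)$ is finite, so its projection to each tree has a center, which is a stable vertex or a stable edge.

In each tree, take the vertex of the center that is nearest to $j(E)$. These vertices define a $j$-invariant $j_1$, which is fixed by every automorphism that fixes $j(E)$. The cyclic subgroup of $E$ whose quotient has invariant $j_1$ is unique, so it is defined over $\Q(j(E))$. In each tree, the orbit of $j_1$ is one vertex or the two ends of an edge. Hence the quotient is central.
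\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
We may assume that $\eps\le1/10$ and that $p$ is large. Suppose that a point $x$ of degree $d$ satisfies $d\,[\Q(j(x)):\Q]^{1/3}\le p^{1-\eps}/2$.

By \cite{HS}, an elliptic curve with integral $j$-invariant has $O(d\log2d)$ torsion points over a number field of degree $d$. So $j(x)$ is not integral, and in particular $x$ is not a CM point. Let $e$ be the degree of the image of $x$ on $X_0(p)$. By Lemma~\ref{lem:Lines},
\begin{equation}\label{eq:Assume}
d\,e^{1/3}\le p^{1-\eps}.
\end{equation}
Replace $x$ by its image under the isogeny of Lemma~\ref{lem:Central}. This increases neither $d$ nor $e$, and the $j$-invariant remains non-integral. So we may assume that $x$ is attached to a central curve.

Let $H$ be the stabilizer of the closed point $x$ in the group of diamond operators, and let $D$ be the image of $x$ on $X=X_1(p)/H$. Then $D$ has degree $e=d/\#H$, and its $\Gamma$-translates are distinct. By \eqref{eq:Assume}, we have $\#H\le p^{1-\eps}$, $e^{4/3}\le p^{1-\eps}$, and
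\[
n=\frac{(p-1)e}{2d}\ge\frac13\,p^\eps e^{4/3}.
\]
Let $h_0$ be the height of $D$. Theorem~\ref{thm:Large} gives
\begin{equation}\label{eq:Final}
h_0\gg m/e\gg p^{1+\eps}e^{1/3}.
\end{equation}

Put $t=\lceil e^{1/3}\rceil$ and $s=100e$. Then $t\le\min(e,p/e)$, and Theorem~\ref{thm:Trace} gives $t|D|^2\ll p^{-\eps/2}eh_0$. Moreover $s\le p^{3/4}$ and
\[
s(1+s/\sqrt p)\ll e^{4/3}\ll np^{-\eps},
\]
so $A-s\Delta$ is nef by Theorem~\ref{thm:Nef}. Theorem~\ref{thm:Upper} now gives $h_0\ll e^{1/3}p\log p$. For large $p$ this contradicts \eqref{eq:Final}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:Torsion} and~\ref{cor:Fibers}]
A point of order $p$ in $E(k)$ gives a closed point of $X_1(p)$ of degree at most $d$. Hence $p^{1-\eps}\ll d\,d_0^{1/3}$. Since $d_0\le d$ and $\eps$ is arbitrary, Corollary~\ref{cor:Torsion} follows.

Above a closed point of degree $e$ on $X_0(p)$, the degrees of the closed points of $X_1(p)$ add up to at most $e(p-1)/2$. Each of these degrees is $\gg p^{1-\eps}e^{-1/3}$. This gives Corollary~\ref{cor:Fibers}.
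\end{proof}

\end{document}
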